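\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}

\title{Non-vanishing of the central values of spinor $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a cuspidal Hecke eigenform of even weight on $\mathrm{Sp}_4(\Z)$, and let $a_F(I)$ be its Fourier coefficient at the identity matrix. In 2016, Blomer pointed out that it is unknown whether $a_F(I)$ can be zero. We prove that it cannot. To do so, we show that $L(1/2,F)$ and $L(1/2,F\otimes\chi_{-4})$ are non-zero for every such $F$ that is not a Saito--Kurokawa lift.
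\end{abstract}
\maketitle

\section{Introduction}
Let
\[
F(Z)=\sum_{T>0}a_F(T)e^{2\pi i\operatorname{tr}(TZ)}
\]
be a cuspidal Hecke eigenform of even weight $k$ on $\mathrm{Sp}_4(\Z)$. Let $L(s,F)$ be its spinor $L$-function, normalized to have center $s=1/2$, and let $I$ be the $2\times2$ identity matrix. If $F$ is not a Saito--Kurokawa lift, then B\"ocherer's conjecture, proved by Furusawa and Morimoto \cite{FM1,FM2}, gives
\begin{equation}\label{eq:FM}
a_F(I)\neq0\quad\Longleftrightarrow\quad L(1/2,F)\,L(1/2,F\otimes\chi_{-4})\neq0 .
\end{equation}
For instance, when the coefficient of discriminant $-3$ is scaled to $1$, the forms of weights $10$ and $12$ and the non-lift of weight $20$ have $a_F(I)=-2$, $10$ and $4$ (see \cite{Sko}).

The numbers $|a_F(I)|^2/\langle F,F\rangle$ are the harmonic weights in the Petersson formula for $\mathrm{Sp}_4(\Z)$ used by Kowalski, Saha and Tsimerman \cite{KST}. Blomer \cite[\S1]{Blo} noted that it is not known whether, or how often, they vanish. He showed that the non-lifts with $L(1/2,F)\ne0$ carry a proportion $\gg1/\log k$ of the total harmonic weight. Further results obtained by averaging over $F$ appear in \cite{Wei,Zha,BD}. For individual forms, Manickam \cite{Man} treats the weaker assertion that the first Fourier--Jacobi coefficient is not identically zero. In degree one, Jin \cite{Jin} and Xue \cite{Xue} recently used half-integral weight forms modulo $2$ to prove that the central values of level one eigenforms, and of certain quadratic twists, are non-zero whenever the sign is $+1$. In degree two we prove the following.

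\begin{theorem}\label{thm:main}
Let $F$ be a cuspidal Hecke eigenform of even weight on $\mathrm{Sp}_4(\Z)$ that is not a Saito--Kurokawa lift. Then
\[
L(1/2,F)\neq0\qquad\text{and}\qquad L(1/2,F\otimes\chi_{-4})\neq0 .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Every cuspidal Hecke eigenform $F$ of even weight on $\mathrm{Sp}_4(\Z)$ has $a_F(I)\neq0$.
\end{corollary}

For odd weight both central values and $a_F(I)$ vanish for sign reasons.

The proof combines $F$ with a newform of weight $4$ to obtain an automorphic form on the definite orthogonal group of $\Z^7$. We show that its theta lift of genus three is non-zero by restricting to products of three elliptic curves and studying the Taylor coefficients $2$-adically. This uses the $2$-integrality of Eisenstein series as polynomials in $G_4$ and $G_6$, due to Gonz\'alez \cite{Gon}. For Hecke characters, the study of central values through Taylor coefficients of theta series goes back to Rodriguez Villegas and Zagier \cite{RVZ}.

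\section{Preliminaries}
Fix $F$ as in Theorem \ref{thm:main} and $\chi=\chi_{-4}^{\delta}$ with $\delta\in\{0,1\}$. By \cite{PSS}, $F$ transfers to a cuspidal representation $\pi_F$ of $\mathrm{GL}_4(\Ad)$ of symplectic type that is unramified at every prime. It is tempered by \cite{Wss}, so its parameter at $2$ is a sum of unramified unitary characters $\nu_1^{\pm1},\nu_2^{\pm1}$. Let $f(\tau)=\eta(2\tau)^4\eta(4\tau)^4$ be the newform of weight $4$ and level $8$, and let $\pi'$ be the representation of $\mathrm{PGL}_2(\Ad)$ attached to $f\otimes\chi_{-4}$.

Give $V=\Q^7$, $L=\Z^7$ and $L_2=\Z_2^7$ the standard inner product. The group $\SO(V)$ is compact at infinity and split at every prime. Let $\cH$ be the space of homogeneous harmonic polynomials of degree $k-4$ in seven variables. Let $\mathbf P\subset\SO(V)(\Q_2)$ be a parabolic subgroup with Levi factor $\mathrm{GL}_1\times\mathrm{GL}_1\times\mathrm{PGL}_2$, and form the unitary representation
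\[
\mathcal I=\operatorname{Ind}_{\mathbf P}^{\SO(V)(\Q_2)}\left(\chi\nu_1\otimes\chi\nu_2\otimes\pi'_2\right).
\]

\begin{proposition}\label{prop:arthur}
Every irreducible summand of $\mathcal I$ is the component at $2$ of an automorphic representation $\Pi$ of $\SO(V)(\Ad)$ that has parameter $(\pi_F\otimes\chi)\boxplus\pi'$, is unramified at all odd primes, and has $\Pi_\infty\cong\cH$.
\end{proposition}
\begin{proof}
The parameter is generic. Its infinitesimal character is $(k-\frac32,\frac32,\frac12)$, which is that of $\cH$, and the summands of $\mathcal I$ belong to its packet at $2$. Modulo the center, its component group is generated by the element $\iota\in\mathrm{Sp}_6(\CC)$ that acts by $-1$ on the four-dimensional summand and by $1$ on the other. By Arthur's multiplicity formula \cite{Art}, proved for this inner form in \cite{Tai} (see also \cite{Ish}), a member of the global packet is automorphic when the product of its local characters at $\iota$ equals $1$.

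At a finite place the four-dimensional summand has the form $\rho\oplus\rho^\vee$. Hence $\iota$ lies in the identity component of the local centralizer, and the local sign is $1$. At infinity $\iota$ is the element $(-1,1,-1)$ of the diagonal torus. The character of the compact form is the restriction of the half-sum $(3,2,1)$ of the positive roots of $\mathrm{Sp}_6$ (see \cite{CR}), and its value is $(-1)^3(-1)^1=1$.
\end{proof}

Since $k$ is even, we may extend $\Pi$ to $\OO(V)=\SO(V)\times\{\pm1\}$ by letting $-1$ act trivially at every place, and $\Pi_\infty$ is still the natural representation on $\cH$.

\begin{proposition}\label{prop:rallis}
If $L(1/2,F\otimes\chi)=0$, then the global theta lift of $\Pi$ to $\mathrm{Mp}_6(\Ad)$ is zero.
\end{proposition}
\begin{proof}
The lifts to $\mathrm{Mp}_{2r}$ with $r<3$ vanish, since otherwise $p^{1/2}$ would be a Satake parameter of $\Pi_p$ for almost all $p$ \cite{Ral}. In this situation the Rallis inner product formula shows that the lift to $\mathrm{Mp}_6$ is zero if the complete standard $L$-function of $\Pi$ vanishes at $1/2$ (\cite{Yam}; see also \cite[\S1]{GQT}). The factors at $2$ and $\infty$ are finite at $1/2$ because $\Pi_2$ and $\Pi_\infty$ are tempered. The remaining factors are those of the product $L(s,F\otimes\chi)L(s,\pi')$ of two entire functions.
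\end{proof}

For a lattice in $\CC$ and $l\ge2$, let $G_{2l}=\sum_{\omega\ne0}\omega^{-2l}$, so that $\wp(t)=t^{-2}+\sum_{l\ge2}(2l-1)G_{2l}t^{2l-2}$.

\begin{proposition}[{\cite[Theorem 7]{Gon}}]\label{prop:eis}
For every $l\geq2$ we have $G_{2l}\in\Z_{(2)}[G_4,G_6]$.
\end{proposition}

For $m=(a,b)\in\F_2^2$, represented in $\{0,1\}^2$, put
\[
\theta_m(\tau,t)=\sum_{x\in a/2+\Z}e^{\pi i\tau x^2+2\pi ixt+\pi ibx},
\]
and write $o=(1,1)$ for the odd characteristic. Let $u\in\CC^\times$, and let $\sigma$ and $\wp$ belong to the lattice $u^{-1}(\Z+\tau\Z)$. For $m\neq o$, let $\omega_m$ be a half-period at which $\theta_m(\tau,ut)$ vanishes, and put $e_m=\wp(\omega_m)$ and $\sigma_m=\sigma\sqrt{\wp-e_m}=1+O(t^2)$. Put $e_o=0$ and $\sigma_o=\sigma$. The classical formulas of Jacobi and Weierstrass give
\begin{equation}\label{eq:jacobi}
\theta_m(\tau,ut)=(\pi u)^{-1/2}\,\vartheta_m\, e^{ct^2}\sigma_m(t),
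\end{equation}
where $c$ does not depend on $m$, and
\begin{equation}\label{eq:thomae}
\vartheta_o=-\prod_{m\ne o}\vartheta_m,\qquad
\vartheta_m^4=\pm(e_{m'}-e_{m''})\quad\text{when }\{m,m',m''\}=\F_2^2\setminus\{o\}.
\end{equation}
Define series $h_m(s)=1+O(s)$ by $\sigma_o(t)=th_o(t^2)$, and by $\sigma_m(t)=h_m(t^2)$ for $m\ne o$. Their coefficients are polynomials over $\Q$ in the $e_m$, whose sum is zero.

We will use three independent lattices, marked by superscripts $r=1,2,3$, and a further variable $\lambda$. Let $R=\Z_{(2)}[\lambda,e_m^{(r)}]$, a polynomial ring in seven variables. For $\m=(m_1,m_2,m_3)\in(\F_2^2)^3$ write
\begin{equation}\label{eq:ghost}
h_{\m}(s)=e^{-\lambda s/2}\prod_{r=1}^3h^{(r)}_{m_r}(s)
=\exp\Big(-\frac12\sum_{l\ge1}G_{\m,l}\frac{s^l}{l}\Big),\qquad A_{\m}=G_{\m,1}.
\end{equation}

\section{A theta relation}
In this section we turn the vanishing of $L(1/2,F\otimes\chi)$ into a family of polynomial identities.

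Let $E\cong\F_2^6$ be the group of even subsets of $\{1,\dots,8\}$ modulo complementation. We abbreviate $\{1,2\}$ to $12$, and so on. The quadratic form $q_0(T)=|T|/2\bmod2$ on $E$ has bilinear form $B(S,T)=|S\cap T|\bmod 2$. For $T\in E$, let $\widetilde T\in\F_2^7$ be the indicator vector of the representative that does not contain $8$, and put $v_T=\one+\widetilde T$, where $\one=(1,\dots,1)$. The $v_T$ are the vectors of odd weight, and
\[
\widetilde S\cdot v_T=B(S,T),\qquad v_S\cdot v_T=1+B(S,T).
\]

Let $\mathbf e_1,\dots,\mathbf e_7$ be the standard basis of $L$. Put $g_8=1$, and for $j\le7$ let $g_j\in\OO(L_2)$ be the reflection in $\one-\mathbf e_j$. Each $g_j$ is a symmetric involution with entries in $\Z_{(2)}$. Its columns reduce modulo $2$ to the $v_T$ with $T$ in the star
\[
\Sigma_j=\{ij:1\le i\le8,\ i\neq j\},
\]
which is an affine basis of $E$. Whenever $j$ is fixed, we label the seven coordinates by $\Sigma_j$ in the same way as the columns of $g_j$.

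Let $K$ be the kernel of reduction modulo $2$ on $\OO(L_2)$. Then
\begin{equation}\label{eq:cosets}
\OO(L_2)=\bigsqcup_{j=1}^8\OO(L)\,g_j\,K.
\end{equation}
Indeed, the rows of an element of $\OO(L_2)$ reduce to orthogonal vectors of weight $1$ or $5$. These are the $v_T$ for seven pairs $T$, any two of which meet. Such pairs form a star, and the star determines the double coset.

Define $q:E\to\{0,1\}$ modulo $2$ by
\begin{equation}\label{eq:q}
q(T)=\begin{cases}
(1+B(1237,T))(1+B(1238,T))&\text{if }\chi=1,\\
q_0(T+78)&\text{if }\chi=\chi_{-4}.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:xi}
There is a character $\xi$ of $K$ with the following property. If $a_r,b_r\in L_2$ satisfy $\sum_r(a_r\cdot v_T)(b_r\cdot v_T)\equiv q(T)$ for all $T$, then
\[
\xi(1+2Y)=(-1)^{\sum_ra_r\cdot Yb_r}.
\]
The reflection in the column of $g_j$ labeled $T$ has $\xi$-value $(-1)^{q(T)}$.
\end{lemma}
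\begin{proof}
The equation $Y+Y^t+2Y^tY=0$ shows that, modulo $2$, the off-diagonal part of $Y$ is the adjacency matrix of a graph with even degrees. Such a graph is a sum of triangles. Hence $Y$ is congruent to a sum of matrices $v_Tv_T^t$, with $v_T$ of weight $1$ or $3$, and $\sum_ra_r\cdot Yb_r$ is congruent to the corresponding sum of values $q(T)$. The formula is therefore independent of the $a_r$ and $b_r$. It defines a character because $1+2Y\mapsto Y\bmod2$ is a homomorphism. For the stated reflection, $Y\equiv v_Tv_T^t$.
\end{proof}

Let $S_3\subset\OO(L)$ permute the first three coordinates. It preserves $q$, so we can extend $\xi$ to $K\rtimes S_3$ by the character $\operatorname{sgn}^\delta$ of $S_3$.

\begin{lemma}\label{lem:type}
The representation $\mathcal I$, with $-1$ acting trivially, contains a non-zero vector on which $K\rtimes S_3$ acts by $\xi$.
\end{lemma}
\begin{proof}
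The vector $\eps_0=\one/\sqrt{-7}\in L_2$ has norm $-1$. Its orthogonal complement is even and unimodular, with reduction $(E,q_0)$. By Hensel's lemma this complement has a hyperbolic basis $\eps_1,\eps_1',\eps_2,\eps_2',\eps_3,\eps_3'$ in which $\eps_1,\eps_2,\eps_3,\eps_3'$ reduce to $1245$, $1346$, $1237$, $1238$. Lemma \ref{lem:xi} gives
\begin{equation}\label{eq:xi}
\xi(1+2Y)=(-1)^{\delta(\eps_1'\cdot Y\eps_1+\eps_2'\cdot Y\eps_2)}\,(-1)^{(\eps_0+\eps_3)\cdot Y(\eps_0+\eps_3')}.
\end{equation}
In particular $\xi(-1)=1$. Take $\mathbf P$ to be the stabilizer of $\langle\eps_1\rangle\subset\langle\eps_1,\eps_2\rangle$. No non-trivial element of $S_3$ preserves the reduction of this flag, so $\pm\mathbf P\cap KS_3=\pm(\mathbf P\cap K)$.

Let $g\in\mathbf P\cap K$ have Levi component $(t_1,t_2,g')$. The first factor in \eqref{eq:xi} is $\chi(t_1t_2)$, which agrees with the inducing characters. The second depends only on $g'$, an isometry of $L'=\Z_2\eps_0+\Z_2\eps_3+\Z_2\eps_3'$ that is trivial modulo $2$. Call this factor $\xi'(g')$. It is enough to find a non-zero vector of $\pi_2'$ transforming by $\xi'$, for it then defines the required element of $\mathcal I$, supported on $\pm\mathbf PKS_3$.

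Identify $\eps_0,\eps_3,\eps_3'$ with
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&0\\-2&0\end{smallmatrix}\right)$.
The norm becomes the determinant, and $\mathrm{PGL}_2$ acts by conjugation. The stabilizer of $L'$ is the normalizer of the Iwahori subgroup, and the Iwahori subgroup is the part acting trivially modulo $2$. The matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has $Y(\eps_0+\eps_3')=-\eps_0$, so its $\xi'$-value is $-1$. By symmetry the same holds for $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. The matrix $\operatorname{diag}(t,1)$ has $\xi'$-value $\chi_{-4}(t)$. Thus
\[
\xi'(g')=(-1)^{b+c}\chi_{-4}(\det g')\qquad\text{for }g'=\begin{pmatrix}a&b\\2c&d\end{pmatrix}.
\]
Now $f(\tau/2)=\eta(\tau)^4\eta(2\tau)^4$ transforms under $\Gamma_0(2)$ by $(-1)^{b+c}$, and the corresponding translate of the new vector is fixed by the diagonal units. Its twist by $\chi_{-4}$ transforms by $\xi'$.
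\end{proof}

Choose $\Pi$ so that $\Pi_2$ contains such a vector. Together with the spherical vectors at the odd primes, it gives an $\cH$-valued automorphic form $\varphi$. Since $L$ has class number one, $\varphi$ is determined by its restriction to $\OO(L_2)$, where
\[
\varphi(\gamma gg')=\xi(g')\,\gamma\varphi(g)\qquad(\gamma\in\OO(L),\ g'\in K\rtimes S_3).
\]
Put $P_j=\varphi(g_j)$. By \eqref{eq:cosets} these polynomials are not all zero. By Lemma \ref{lem:xi}, $P_j$ has parity $(-1)^{q(T)}$ in the variable $t_T$. We also have
\begin{equation}\label{eq:sym}
P_{\varsigma(j)}=\operatorname{sgn}(\varsigma)^\delta\,\varsigma P_j\qquad(\varsigma\in S_3).
\end{equation}
Define a functional on power series $\Phi$ in variables $s_T$, $T\in\Sigma_j$, by
\[
\ell_j(\Phi)=P_j(\partial_t)\Big[\Phi\big((t_T^2)_T\big)\prod_{T\in\Sigma_j}t_T^{q(T)}\Big]_{t=0}.
\]
It is supported in a single degree, and it is zero only if $P_j=0$. Since $P_j$ is harmonic,
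\begin{equation}\label{eq:harm}
\ell_j\Big(\Phi\cdot\sum_{T\in\Sigma_j}s_T\Big)=0\qquad\text{for all }\Phi.
\end{equation}

For an affine map $\mu=(\mu_1,\mu_2,\mu_3):E\to(\F_2^2)^3$, let $n_\mu(T)$ be the number of $r$ with $\mu_r(T)=o$. Call $\mu$ \emph{admissible} if $n_\mu\equiv q\pmod2$. Put
\[
D_\mu=\{T:n_\mu(T)\geq2\},\qquad
s_{\mu,j}=\prod_{T\in\Sigma_j\cap D_\mu}s_T,\qquad
H_{\mu,j}=\prod_{T\in\Sigma_j}h_{\mu(T)}(s_T).
\]

\begin{proposition}\label{prop:relation}
Suppose that $L(1/2,F\otimes\chi)=0$. Then for every admissible $\mu$ we have
\begin{equation}\label{eq:relation}
\sum_{j=1}^8c_j\,\ell_j(s_{\mu,j}H_{\mu,j})=0\qquad\text{in }R\otimes\CC,
\end{equation}
where each $c_j$ is, up to sign, a possibly empty product of differences $e^{(r)}_m-e^{(r)}_{m'}$ with $m\neq m'$. If $\chi=1$ and $\mu$ is constant on the cosets of $N=\langle12,13\rangle$, then the terms $j=1,2,3$ are equal.
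\end{proposition}
\begin{proof}
For $a,b\in L_2$ let $\phi_{a,b}$ be the function on $V\otimes\Q_2$ that is supported on $a/2+L_2$ and equals $i^{\,2x\cdot b}$ there. We have $g\phi_{a,b}=\phi_{ga,gb}$ for $g\in\OO(L_2)$, and $\phi_{a+2a',b+2b'}=(-1)^{a\cdot b'}\phi_{a,b}$. Write $\mu_r(T)=(a_r\cdot v_T,b_r\cdot v_T)$ with $a_r,b_r\in\{0,1\}^7$, and put $\phi=\bigotimes_r\phi_{a_r,b_r}$. By Lemma \ref{lem:xi}, $K$ acts on $\phi$ by $\xi$. The integral
\[
\int_{\OO(L_2)}\ \sum_{x_1,x_2,x_3\in\frac12L}(g\phi)(x_1,x_2,x_3)\,
\varphi(g)\Big(\sum_ru_rx_r\Big)\,e^{\pi i\sum_r\tau_r\,x_r\cdot x_r}\,dg
\]
is a finite sum of values of theta lifts of vectors of $\Pi$. It therefore vanishes by Proposition \ref{prop:rallis}.

The integrand is constant on each double coset in \eqref{eq:cosets}, and these have equal volume. Its value at $g_j$ is
\[
\pm(2\pi i)^{4-k}\,P_j(\partial_t)\Big[\prod_{T\in\Sigma_j}\prod_{r=1}^3\theta_{\mu_r(T)}(\tau_r,u_rt_T)\Big]_{t=0}.
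\]
Substitute \eqref{eq:jacobi}. By \eqref{eq:harm} we may replace the Gaussian factor by $\exp(-\lambda\sum_Tt_T^2/2)$. The factors $\sigma_o$ contribute $\prod_Tt_T^{n_\mu(T)}=s_{\mu,j}\prod_Tt_T^{q(T)}$. Up to sign and a non-zero factor independent of $j$, the value at $g_j$ is thus
\[
\ell_j(s_{\mu,j}H_{\mu,j})\prod_{T,r}\vartheta^{(r)}_{\mu_r(T)}.
\]

Eliminate $\vartheta_o^{(r)}$ using \eqref{eq:thomae}. For $m\neq o$ the exponent of $\vartheta_m^{(r)}$ becomes the number of $T\in\Sigma_j$ with $\mu_r(T)\in\{m,o\}$. This is the number of odd coordinates of $g_jy$, where $y$ is $a_r$, $b_r$ or $a_r+b_r+\one$, according to $m$. It is congruent to $y\cdot y$ modulo $4$, whatever $j$ is. After removing a common factor, only fourth powers of the $\vartheta_m^{(r)}$ remain, and \eqref{eq:thomae} gives \eqref{eq:relation}. This is a polynomial identity because $\lambda$ and the three lattices are arbitrary.

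Under the last hypothesis the $a_r$ and $b_r$ are fixed by $S_3$. The final assertion then follows from \eqref{eq:sym}.
\end{proof}

\section{Divisibility results}
We next determine the series $H_{\mu,j}$ modulo $2$ in suitable integral structures. Since $2^n/n!\in2\Z_{(2)}$ for $n\ge1$, we have
\begin{equation}\label{eq:exp}
\exp(2y)\equiv1\pmod2
\end{equation}
in each ring of formal series below, whenever $y$ has no constant term.

\begin{lemma}\label{lem:ghost}
The coefficients $G_{\m,l}$ in \eqref{eq:ghost} lie in $R$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Modulo $2$, $A_\m$ is an affine function of $\m$. Its values on any affine basis of $(\F_2^2)^3$ are free generators of the ring $R$.
\item We have $G_{\m,2}\equiv A_\m^2+Q$ and $G_{\m,3}\equiv C\pmod 2$, where $Q=\lambda^2+\sum_rG_4^{(r)}$ and $C=\sum_rG_6^{(r)}$.
\item If $\m_0+\dots+\m_5=0$ and $\mathbf o=(o,o,o)$, then
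\[
h_{\m_1}\cdots h_{\m_5}\in h_{\m_0}\,h_{\mathbf o}^4\cdot(1+sR[[s]]).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider one lattice, and write $\log h_m=-\frac12\sum_lG_{m,l}s^l/l$ with $s=t^2$. Since
\[
\prod_{m\ne o}(X-e_m)=X^3-15G_4X-35G_6,
\]
Proposition \ref{prop:eis} shows that $G_{o,l}=G_{2l}\in R$ for $l\geq2$, and that $s\wp\in1+s^2R[[s]]$. Also $G_{o,1}=0$. For $m\neq o$ put $d_m=(e_m-e_{m'})(e_m-e_{m''})$, with $m',m''$ as in \eqref{eq:thomae}. Then
\[
\sum_{l\ge1}(2l-1)G_{m,l}s^{l-1}=\wp(t+\omega_m)=e_m+\frac{d_m}{\wp(t)-e_m}
=e_m+d_ms+e_md_ms^2+\cdots
\]
lies in $R[[s]]$. Moreover $d_m\equiv e_{m'}e_{m''}\pmod 2$. Hence, for all four $m$,
\[
G_{m,1}=e_m,\qquad G_{m,2}\equiv e_m^2+G_4,\qquad G_{m,3}\equiv G_6\pmod2.
\]
The four $e_m$ have sum zero, so $m\mapsto e_m\bmod 2$ is the generic affine function vanishing at $o$. Summing over the three lattices gives integrality, (i) and (ii).

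For (iii), put $\kappa_m=h_m/h_o$. The series $\kappa_m^2=s(\wp-e_m)$ for $m\ne o$, and the series $\prod_{m\ne o}\kappa_m=-t^3\wp'/2$, lie in $1+sR[[s]]$. Thus $m+o\mapsto\kappa_m$ is a homomorphism modulo this group, and (iii) follows.
\end{proof}

For the case $\chi=1$ we introduce graded rings $\cD_j$, for $j\in\{1,4,5,6,7,8\}$, in the variables $s_T$, $T\in\Sigma_j$. We use multi-index notation.

For $j\geq4$, let $2w_1,2w_2,2w_3$ be the elementary symmetric functions of $s_{1j},s_{2j},s_{3j}$, and let $2w_4,\dots,2w_7$ be the other four variables. Let $\cD_j$ have $\Z_{(2)}$-basis $w^\beta/\beta!$, and put $J_j=2\cD_j$.

For $j=1$, put
\[
z=-s_{12}-s_{13},\quad 2w_1=s_{12}s_{13}-z^2,\quad 2w_2=z^3,\quad 2w_{i-1}=s_{1i}-z\quad(4\le i\le8).
\]
Let $\cD_1$ have $\Z_{(2)}$-basis $z^dw^\beta/\beta!$ with $0\le d\le2$, and put $J_1=2\cD_1+z\cD_1$.

In each case $\cD_j$ spans the polynomials invariant under the stabilizer of $j$ in $S_3$. We write $\widehat\cD_j$ and $\widehat J_j$ for the completions of $R\otimes\cD_j$ and $R\otimes J_j$ with respect to the grading.

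\begin{lemma}\label{lem:z}
For every $n\ge1$ we have $z^{2n}/n!\in J_1$.
\end{lemma}
\begin{proof}
This is clear for $n=1$. For $n\geq2$ write $2n=3b+d$ with $0\le d\le2$. Then $2b\geq n$, and
\[
\frac{z^{2n}}{n!}=\frac{2^bb!}{n!}\,z^d\,\frac{w_2^b}{b!}.
\]
The first factor has the same $2$-adic valuation as $(2b)!/n!$, so it is integral. If $d=0$, then $2b>n$ and the factor is even.
\end{proof}

\begin{lemma}\label{lem:untwisted}
Suppose that $\mu$ factors through $E/N$, and let $j\in\{1,4,5,6,7,8\}$. Then $H_{\mu,j}\in\widehat\cD_j$, and
\[
H_{\mu,j}\equiv\exp(\gamma_1w_1+\dots+\gamma_7w_7)\pmod{\widehat J_j}.
\]
Here two of the $\gamma_i$ are $G_{\m,2}$ and $G_{\m,3}$ for some $\m\in\mu(E)$. The other five are the $A_{\mu(T)}$, with $T$ running over an affine basis of $E/N$.
\end{lemma}
\begin{proof}
Put $\Psi=2\log H_{\mu,j}$ and $\psi_i=2w_i$. Recall that the derivative of $\frac1l\sum_\nu y_\nu^l$ with respect to the $i$th elementary symmetric function of the $y_\nu$ is, up to sign, the complete symmetric function of degree $l-i$. In particular it has integer coefficients.

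Let $j\geq4$ and $\m=\mu(1j)=\mu(2j)=\mu(3j)$. Then $\Psi$ is a power series in the $\psi_i$ whose first derivatives have coefficients in $R$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\log H_{\mu,j}=\sum_{\beta\neq0}2^{|\beta|-1}\Psi_\beta\frac{w^\beta}{\beta!}\qquad\text{with }\Psi_\beta\in R.
\end{equation}
By \eqref{eq:exp} only the linear terms matter modulo $2$. Up to sign, their coefficients are $A_\m$, $G_{\m,2}$, $G_{\m,3}$ and the four remaining $A_{\mu(T)}$. The image of $\Sigma_j$ in $E/N$ is an affine basis, so this case is proved.

Let $j=1$ and $\m=\mu(12)=\mu(13)$. We have
\begin{equation}\label{eq:six}
12+14+15+16+17+18=13\in N,
\end{equation}
so $14,\dots,18$ is an affine basis of $E/N$. Expand $\Psi$ in the six $\psi_i$ with $i\neq2$, keeping $z$ fixed. The terms with $\beta\ne0$ are as in \eqref{eq:taylor}, now with $\Psi_\beta\in R[[z]]$. Modulo $\widehat J_1$ their exponential is
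\[
\exp\Big(G_{\m,2}w_1+\sum_{i=4}^8A_{\mu(1i)}w_{i-1}\Big).
\]
It remains to treat the value of $H_{\mu,1}$ when these six variables vanish. There $s_{1i}=z$ for $i\ge4$ and $\{s_{12},s_{13}\}=\{\zeta z,\zeta^2z\}$, where $\zeta$ is a primitive cube root of unity. By \eqref{eq:six} and Lemma \ref{lem:ghost}(iii), this value is
\[
h_\m(z)h_\m(\zeta z)h_\m(\zeta^2z)\cdot h_{\mathbf o}(z)^4\cdot U(z),\qquad U\in1+zR[[z]].
\]
For the first three factors we have
\[
h_\m(z)h_\m(\zeta z)h_\m(\zeta^2z)=\exp\Big(-\sum_{l\geq1}2^{l-1}(l-1)!\,G_{\m,3l}\frac{w_2^l}{l!}\Big)\equiv\exp(G_{\m,3}w_2)\pmod2.
\]
Finally, $h_{\mathbf o}(z)^4=\prod_l\exp(-2G_{\mathbf o,l}z^l/l)$. The factors with $l$ odd are covered by \eqref{eq:exp}. For $l=2n$, the non-constant terms are $R$-multiples of $z^{2nd}/(n^dd!)$ with $d\geq1$. Since $n^dd!$ divides $(nd)!$, these lie in $\widehat J_1$ by Lemma \ref{lem:z}.
\end{proof}

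For the case $\chi=\chi_{-4}$ we need a different factorization.

\begin{lemma}\label{lem:twisted}
For any $\mu$ and $j$, put $s_T=2w_T$ and $\Lambda=\sum_{T\in\Sigma_j}A_{\mu(T)}w_T$. Then
\[
H_{\mu,j}=\exp(-\Lambda-\Lambda^2)\,\exp\Big(-Q\Big(\sum_Tw_T\Big)^2\Big)\,U,\qquad U\in1+2R[[w]].
\]
Moreover $\exp(-\Lambda-\Lambda^2)=\sum_{n\ge0}b_n(-\Lambda)^n/n!$, where the $b_n$ are odd integers.
\end{lemma}
\begin{proof}
We have $\log H_{\mu,j}=-\sum_l\frac{2^{l-1}}l\sum_TG_{\mu(T),l}w_T^l$. The number $2^{l-1}/l$ is $1$ for $l=1,2$, and it lies in $2\Z_{(2)}$ for $l\geq3$. The first assertion follows from Lemma \ref{lem:ghost}(ii) and \eqref{eq:exp}. For the second, $b_n=\sum_d(-1)^d\binom n{2d}\frac{(2d)!}{d!}$, and the terms with $d\geq1$ are even.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Fix a valuation ring $\cO$ of $\CC$ with residue field $\F$ of characteristic $2$. The field $\F$ is algebraically closed. A bar denotes reduction modulo the maximal ideal of $\cO$. In each case we will scale $\varphi$ so that its reduction is non-zero, and then obtain a contradiction from \eqref{eq:relation}.

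We first take $\chi=1$. The function $q$ factors through $E/N$, where it is the indicator function of the plane $\{12,45,46,56\}$. The three parallel planes are
\begin{equation}\label{eq:planes}
\{14,15,16,78\},\qquad\{17,48,58,68\},\qquad\{18,47,57,67\}.
\end{equation}

\begin{lemma}\label{lem:mu}
Let $\chi=1$. Let $D\subset E/N$ consist of two points from one of the planes \eqref{eq:planes} and one point from each of the other two. There is an admissible $\mu$, factoring through $E/N$, such that $D_\mu$ is the preimage of $D$ and such that, for each $j$, the $\gamma_i$ of Lemma \ref{lem:untwisted} are algebraically independent in $R\otimes\F$.
\end{lemma}
\begin{proof}
Identify $\F_2^2$ affinely with $\F_4=\F_2(\rho)$ so that $o$ becomes $0$. Consider the four-dimensional affine space
\[
M=\{(m,m,\rho+\epsilon)\}\cup\{(m,m+1,\epsilon)\}\qquad(m\in\F_4,\ \epsilon\in\F_2).
\]
Its points with an odd number of zero coordinates form the plane
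\[
\{(0,1,1),\ (1,0,1),\ (\rho,\rho^2,0),\ (\rho^2,\rho,0)\}.
\]
Its points with at least two zero coordinates are $(0,1,0)$, $(1,0,0)$, $(0,0,\rho)$ and $(0,0,\rho^2)$. The first two lie in one parallel plane, and the last two lie one in each of the others. Adding a third point from the plane that contains two extends this set to an affine basis, and the same is true of $D$. Matching the two bases gives an affine bijection $\mu:E/N\to M$ that is admissible and has the required $D_\mu$.

Work modulo $2$, and put $x_r=e^{(r)}_1$ and $y_r=e^{(r)}_\rho$. Then
\[
G_4^{(r)}=x_r^2+x_ry_r+y_r^2,\qquad G_6^{(r)}=x_r^2y_r+x_ry_r^2.
\]
Use $A_\m$ and the $x_r,y_r$ as coordinates. The five linear forms among the $\gamma_i$ span the same space as
\[
A_\m,\quad x_1+x_2,\quad y_1+y_2,\quad x_3,\quad x_2+y_3.
\]
These are killed by $\partial_{y_1}+\partial_{y_2}$ and by $\partial_{x_1}+\partial_{x_2}+\partial_{y_3}$. By Lemma \ref{lem:ghost}(ii), the two derivations send $(G_{\m,2},G_{\m,3})$ to $(a,a^2)$ and $(b,b^2)$, where $a=x_1+x_2$ and $b=y_1+y_2+x_3$. Since $ab(a+b)\neq0$, the Jacobian of the $\gamma_i$ is non-zero.
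\end{proof}

\begin{proposition}\label{prop:untwisted}
We have $L(1/2,F)\neq0$.
\end{proposition}
\begin{proof}
Suppose otherwise, and let $j$ run over $\{1,4,5,6,7,8\}$. By \eqref{eq:sym}, these $\ell_j$ are not all zero, and each is determined by its restriction to $\cD_j$. Scale $\varphi$ so that $\ell_j(\cD_j)\subset\cO$ for all these $j$ and some reduction $\bar\ell_j$ is non-zero. For $\mu$ as in Lemma \ref{lem:mu}, Proposition \ref{prop:relation} gives
\begin{equation}\label{eq:reduced}
3\bar c_1\bar\ell_1(s_{\mu,1}H_{\mu,1})+\sum_{j=4}^8\bar c_j\bar\ell_j(s_{\mu,j}H_{\mu,j})=0
\end{equation}
in the domain $R\otimes\F$, and every $\bar c_j$ is non-zero. If $j\geq4$ and $s_{\mu,j}\neq1$, then $s_{\mu,j}\in2\cD_j$ and the $j$th term disappears. We use the following sets $D$.
\[
\begin{array}{c|c|c}
D& s_{\mu,1}\bmod2\cD_1& j\ge4\text{ with }s_{\mu,j}=1\\ \hline
\{15,17,68,47\}&z^2&\text{none}\\
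\{14,58,68,47\}&z&\text{none}\\
\{78,58,68,47\}&1&\text{none}\\
\{15,17,68,18\}&0&4\\
\{14,58,68,18\}&z^2&7
\end{array}
\]
Since $z^3\in2\cD_1$, the first row and Lemma \ref{lem:untwisted} give
\[
\sum_\beta\bar\ell_1\big(z^2w^\beta/\beta!\big)\,\bar\gamma^\beta=0.
\]
The $\bar\gamma_i$ are algebraically independent, so $\bar\ell_1(z^2w^\beta/\beta!)=0$ for all $\beta$. The second row now gives $\bar\ell_1(zw^\beta/\beta!)=0$ in the same way, and then the third gives $\bar\ell_1(w^\beta/\beta!)=0$. Hence $\bar\ell_1=0$.

In each of the last two rows a single term of \eqref{eq:reduced} remains, and the same argument yields $\bar\ell_4=\bar\ell_7=0$. Permuting $4,5,6$ and interchanging $7,8$ in these two sets $D$ yields $\bar\ell_5=\bar\ell_6=\bar\ell_8=0$. This contradicts the scaling.
\end{proof}

Now let $\chi=\chi_{-4}$. Suppose that $E=U_1\oplus U_2\oplus U_3$ is an orthogonal sum of planes $U_r=\langle S_r,S_r'\rangle$. Define an affine bijection $\mu$ by
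\begin{equation}\label{eq:mutw}
\mu_r=(a_{S_r},a_{S_r'}),\qquad a_S(T)=q(T+S)+q(T)=q_0(S)+B(S,T+78).
\end{equation}
The functions $\sum_ra_{S_r}a_{S_r'}$ and $q$ have the same increments in the six directions $S_r,S_r'$, and both have $36$ zeros. They are therefore equal, so $\mu$ is admissible. We regard the pairs in $D_\mu$ as the edges of a graph $\Gamma_\mu$ on $\{1,\dots,8\}$.

\begin{lemma}\label{lem:graphs}
The following are orthogonal decompositions of $E$, with the indicated graphs. In {\rm(b)} we take $\{a,b,c,d,i,j\}=\{1,\dots,6\}$ with $i\le2<j$.
\[
\begin{array}{c|ccc|l}
&U_1&U_2&U_3&\text{edges of }\Gamma_\mu\\ \hline
\mathrm{(a)}&\langle28,3478\rangle&\langle34,1238\rangle&\langle56,2578\rangle&12,\ 18,\ 23,\ 24,\ 56\\
\mathrm{(b)}&\langle7a,7b\rangle&\langle8c,8d\rangle&\langle ij,7abi\rangle&ab,\ cd,\ 78\\
\mathrm{(c)}&\langle57,58\rangle&\langle13,14\rangle&\langle26,1234\rangle&15,\ 25,\ 35,\ 45,\ 56,\ 26,\ 78
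\end{array}
\]
None of these planes contains $12$.
\end{lemma}
\begin{proof}
Orthogonality and the last assertion are immediate. Write $[X]$ for the set of pairs inside $X$, and $[X|Y]$ for the set of pairs joining $X$ to $Y$. By \eqref{eq:mutw}, the pairs $T$ with $\mu_r(T)=o$ are as follows.
\[
\begin{array}{c|ccc}
&r=1&r=2&r=3\\ \hline
\mathrm{(a)}&[8|156]\cup[2|347]&[128]\cup[567]&[56]\cup[278|134]\\
\mathrm{(b)}&[ab]\cup[7|8cdij]&[cd]\cup[8|7abij]&[7ab]\cup[8cd]\\
\mathrm{(c)}&[78]\cup[5|12346]&[25678]&[26]\cup[134|578]
\end{array}
\]
The edges of $\Gamma_\mu$ are the pairs that occur at least twice in a row.
\end{proof}

\begin{proposition}\label{prop:twisted}
We have $L(1/2,F\otimes\chi_{-4})\neq0$.
\end{proposition}
\begin{proof}
Suppose otherwise. With $s_T=2w_T$, define polynomials in $\alpha=(\alpha_1,\dots,\alpha_7)$ by
\[
p_j(\alpha)=\ell_j\Big(\exp\Big(-\sum_{T\in\Sigma_j}(g_j\alpha)_T\,w_T\Big)\Big)\qquad(1\le j\le8).
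\]
They are not all zero. By \eqref{eq:sym}, $p_3$ changes sign when $\alpha_1$ and $\alpha_2$ are interchanged. Thus $p_3$ vanishes on the hyperplane $\alpha_1=\alpha_2$.

Choose $\alpha^0\in\cO^7$ such that $\alpha^0_1=\alpha^0_2$ and $\bar\alpha^0_2,\dots,\bar\alpha^0_7$ are linearly independent over $\F_2$. Let $\cD\supset\cO[\alpha]$ be the ring of polynomials whose derivatives of all orders $\geq0$ at $\alpha^0$ lie in $\cO$. Its reduction $\bar\cD$ is the divided power algebra over $\F$ in $y=\alpha_1-\alpha_2$ and the $\alpha_i-\alpha_i^0$ with $i\geq2$. An element of $\bar\cD$ with non-zero constant term is a unit. Scale $\varphi$ so that every $p_j$ lies in $\cD$ and some $\bar p_j$ is non-zero.

Let $\mu$ come from a decomposition in which no $U_r$ contains $12$. By Lemma \ref{lem:ghost}(i) we may identify $R$ with $\Z_{(2)}[\alpha]$ through $\alpha_i=A_{\mu(i8)}$, and then $A_{\mu(T)}\equiv v_T\cdot\alpha\pmod2$ for every $T$. Each factor of $c_j$ is congruent to $\widetilde S\cdot\alpha$ for some non-zero $S$ in one of the $U_r$. Since $S\neq12$, the choice of $\alpha^0$ shows that $\bar c_j$ is a unit of $\bar\cD$.

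Fix $j$, and let $\partial_{j,T}$ be the derivative along the column of $g_j$ labeled $T$. For $T\in\Sigma_j$ we can write $A_{\mu(T)}=(g_j\alpha')_T$, where $\alpha'$ is a vector of linear forms congruent to $\alpha$ modulo $2$. Taylor's formula gives $p(\alpha')\equiv p(\alpha)\pmod{2\cD}$ for all $p\in\cD$.

Now apply Lemma \ref{lem:twisted}. The factor involving $Q$ can be dropped by \eqref{eq:harm}. Since $\ell_j$ is supported in one degree, $\ell_j(w^\beta e^{-\Lambda-\Lambda^2})$ is an odd multiple of
\[
\ell_j(w^\beta e^{-\Lambda})=(-1)^{|\beta|}(\partial_j^\beta p_j)(\alpha')\in\cD,
\qquad\text{where }\partial_j^\beta=\prod_T\partial_{j,T}^{\beta_T}.
\]
Writing $\deg j$ for the degree of $j$ in $\Gamma_\mu$, we conclude that
\begin{equation}\label{eq:leading}
\ell_j(s_{\mu,j}H_{\mu,j})\in2^{\deg j}\Big(\Big(\prod_{T\in\Sigma_j\cap D_\mu}\partial_{j,T}\Big)p_j+2\cD\Big).
\end{equation}

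We insert \eqref{eq:leading} into \eqref{eq:relation} for the decompositions of Lemma \ref{lem:graphs}. In (a) the only isolated vertex is $7$, so $\bar p_7=0$. Interchanging $7$ and $8$ in (a) gives $\bar p_8=0$. In (b) the isolated vertices are $i$ and $j$, so $\bar p_i$ is a unit multiple of $\bar p_j$. Hence $\bar p_1,\dots,\bar p_6$ are unit multiples of one another, and all of them are non-zero.

Define the order of a non-zero element of $\bar\cD$ to be the least $n$ for which the $n$th divided power of $y$ occurs in it. Multiplication by a unit preserves the order, so $\bar p_1,\dots,\bar p_6$ have a common order $n$. Since $p_3$ vanishes when $y=0$, we have $n\geq1$.

In (c) no vertex is isolated, and the vertices of degree one are $1,3,4,7,8$. Dividing \eqref{eq:relation} by $2$ and using $\bar p_7=\bar p_8=0$, we obtain
\[
\bar c_1\,\partial_{1,15}\,\bar p_1+\bar c_3\,\partial_{3,35}\,\bar p_3+\bar c_4\,\partial_{4,45}\,\bar p_4=0.
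\]
We have $\partial_{j,T}\,y\equiv B(12,T)\pmod2$, which is $1$ for $T=15$ and $0$ for $T=35,45$. So the first term has order exactly $n-1$, while each of the others is zero or has order at least $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
The theorem is the combination of Propositions \ref{prop:untwisted} and \ref{prop:twisted}. For a form that is not a Saito--Kurokawa lift, the corollary then follows from \eqref{eq:FM}.

Suppose that $F$ is the lift of a level one eigenform $f_0$ of weight $2k-2$. Then $a_F(I)$ is the fourth coefficient of the corresponding form in Kohnen's plus space. By \cite{KZ} it is non-zero exactly when $L(1/2,f_0\otimes\chi_{-4})\neq0$. Xue \cite[Theorem 1.2]{Xue} proves this non-vanishing for every level one eigenform of weight $2\bmod4$.
\end{proof}

\end{document}
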